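# Symmetric differentials and nonlinear representations of fundamental groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Esnault asked whether a projective manifold with infinite fundamental group carries a nonzero symmetric differential. Brunebarbe, Klingler and Totaro proved this when the group has an infinite linear image. We prove it when the group has an infinite image in the volume-preserving $C^1$-diffeomorphisms of any closed manifold. We also show that on a projective manifold without symmetric differentials, every square-integrable measurable cocycle of the fundamental group, over any local field, preserves a field of norms. The main tool is an untwisting theorem: if all linear representations of the fundamental group have finite image, then a line bundle with a nonzero section twisted by an isometric $L^p$-representation has non-negative Iitaka dimension.

## 1. Introduction

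### 1.1. Esnault's question beyond linear groups

Nonabelian Hodge theory turns representations of the fundamental group into holomorphic objects, on projective manifolds [Sim92] and on klt spaces [GKPT]. One consequence is the theorem of Brunebarbe, Klingler and Totaro [BKT13]: if $\pi_1(X)$ has a finite-dimensional representation with infinite image, then $H^0(X,\operatorname{Sym}^m\Omega^1_X)\neq0$ for some $m\ge1$.

Esnault asked whether it suffices that $\pi_1(X)$ is infinite. Linear representations alone cannot decide this, because there are projective surfaces whose fundamental group is infinite and has no non-trivial finite quotient [HW26]. Our first result replaces matrices by diffeomorphisms.

**Theorem 1.1** (Volume-preserving actions). *Let $X$ be a complex projective manifold and $M$ a closed manifold with a smooth positive density $\mu$. If there is a homomorphism $\pi_1(X)\to\operatorname{Diff}^1(M,\mu)$ with infinite image, then $X$ has a nonzero symmetric differential.*

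The dimensions of $X$ and $M$ are arbitrary, and no ergodicity or hyperbolicity is assumed. The theorem applies in particular to groups of symplectomorphisms.

The derivative of an action is a cocycle, and the proof goes through a theorem on general cocycles. Let a group $\Gamma$ preserve a standard probability space $(\Omega,\mu)$, and let $K$ be a local field. A *cocycle* is a measurable map $\alpha:\Gamma\times\Omega\to\mathrm{GL}_r(K)$ with $\alpha(\gamma\gamma',\omega)=\alpha(\gamma,\gamma'\omega)\,\alpha(\gamma',\omega)$. It is *square-integrable* if $\log\|\alpha(\gamma,\cdot)^{\pm1}\|\in L^2(\Omega)$ for every $\gamma$.

**Theorem 1.2** (Measurable cocycles). *Let $X$ be a projective manifold without nonzero symmetric differentials. Then every square-integrable cocycle of $\pi_1(X)$ preserves a measurable field of norms on $K^r$. The norms can be taken Hermitian if $K$ is archimedean, and ultrametric otherwise.*

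### 1.2. Removing infinite-dimensional twists

The proof in [BKT13] shows that a representation is rigid, then that it is integral, and finally uses its Galois conjugates to obtain discrete monodromy. These steps are not available for cocycles. We replace them by the following statement about arbitrary vector bundles.

**Theorem 1.3** (Untwisting). *Let $X$ be a projective manifold such that all finite-dimensional complex representations of $\pi_1(X)$ have finite image. Let $\mathcal V$ be a vector bundle on $X$, and let $0<p<\infty$. If $\mathcal V$ has a nonzero section twisted by an isometric representation of $\pi_1(X)$ on a subspace of an $L^p$-space, then $H^0(X,\operatorname{Sym}^m\mathcal V)\ne0$ for some $m\ge1$.*

Twisted sections are defined precisely in Definition 4.1. The case $p=2$ covers unitary local systems of infinite rank. The proof of Theorem 1.2 also needs exponents $p<1$.

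### 1.3. Limits of the results

We do not answer Esnault's question in full. Our results leave open the case of an infinite Kazhdan group that has none of the representations, cocycles or actions considered here.

The hypothesis on $\pi_1(X)$ in Theorem 1.3 cannot be omitted, as non-torsion unitary flat line bundles show. Our proofs use both $p<\infty$ and the invariance of $\mu$.

### 1.4. Applications

**Corollary 1.4.** *Let $X$ be a projective manifold without nonzero symmetric differentials, and let $\Gamma=\pi_1(X)$.*

1. *The group $\Gamma$ has Kazhdan's property (T).*
2. *If $\Gamma$ acts by $C^1$-diffeomorphisms on a closed manifold and preserves a Borel probability measure, then all its elements have zero Lyapunov exponents and zero entropy for that measure.*
3. *No quotient of $\Gamma$ is $L^2$-measure equivalent to an infinite, finitely generated linear group.*

If $X$ is a normal projective variety, for instance a klt space, then $\pi_1(X)$ is a quotient of the fundamental group of a resolution. Theorems 1.1 and 1.2 and Corollary 1.4 therefore hold for $X$, with reflexive symmetric differentials.

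### 1.5. Relation to earlier work

The closest result is [BKT13], which builds on work of Arapura, Katzarkov, Zuo and Klingler. We use its main theorem and the extremal argument of its Lemma 1.4. The quasi-projective linear case is treated in [BDDM]. For the regular representation, Theorem 1.3 follows from Gromov's use of Poincaré series, with no hypothesis on the group; see [BC15].

Several other ideas are borrowed. Harmonic forms with Hilbert space coefficients come from [Mok95, KS97], and Mok used the foliations they define to construct fibrations [Mok00]. Harmonic maps along the leaves of a measured foliation go back to [Gro91, CZ94]. Section 3 adapts arguments of H. Cartan [Car35], in the spirit of Molino's theory [Mol88].

The almost invariant vectors of Sections 6 and 7 follow Zimmer, who proved that a Kazhdan group preserving a volume and a measurable metric has discrete spectrum [Zim91]. The recent preprint [ZP26] obtains an invariant smooth metric for sufficiently smooth actions of this kind, and for those actions it could replace Section 7. We give a direct argument in class $C^1$.

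### 1.6. Outline

Section 2 collects known facts. Section 3 constructs transverse vector fields from recurrent leaves. This construction is used for Theorem 1.3 in Section 4, and again in Section 5, where we study invariant measures on spaces of harmonic maps. Theorem 1.2 and Corollary 1.4 are proved in Section 6, and Theorem 1.1 in Section 7.

## 2. Notation and standard facts

### 2.1. Conventions

Manifolds are connected, and a tilde denotes the universal cover. We abbreviate "plurisubharmonic" to "psh" and allow the function $-\infty$. Projective bundles are normalised so that $H^0(\mathbb P(\mathcal V),\mathcal O(m))=H^0(X,\operatorname{Sym}^m\mathcal V)$.

A group is *linearly finite* if all its finite-dimensional complex representations have finite image. This property passes to subgroups of finite index and forces $b_1=0$.

**Theorem 2.1** ([BKT13, Thm. 0.1]). *A projective manifold without nonzero symmetric differentials has linearly finite fundamental group.* ∎

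**Fact 2.2** ([Mok95, KS97]). *If the fundamental group of a compact Riemannian manifold does not have property (T), then some flat bundle of real Hilbert spaces with orthogonal monodromy carries a nonzero harmonic one-form.* ∎

We use property (T) in the following form. If $(v_j)$ is a sequence in a unitary representation with $\gamma v_j-v_j\to0$ for each $\gamma$, then the distance from $v_j$ to the invariant vectors tends to zero. In particular, $\sup_\gamma\|\gamma v_j-v_j\|\to0$.

### 2.2. Algebraic leaves and non-vanishing

**Lemma 2.3** (Algebraicity). *Let $P$ be a projective manifold and $\mathcal F$ a holomorphic foliation of codimension $r$ on $P$, regular on a dense Zariski-open set $P^\circ$. Let $T$ be a closed positive $(1,1)$-current on $P$ with continuous potentials, which on $P^\circ$ is locally pulled back from transversals. Suppose that some transversal $\Sigma\subset P^\circ$ meets each leaf of $\mathcal F|_{P^\circ}$ in at most $N$ points, and that $T|_\Sigma$ dominates a positive form. Then $\mathcal F$ is induced by a dominant rational map $P\dashrightarrow S$ with irreducible general fibres.*

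*Proof.* The Bedford–Taylor product $T^r$ is a holonomy-invariant transverse measure. For a Kähler form $\omega$ and $n=\dim P$, Fubini's theorem in foliation charts gives
$$\int_\Sigma\Bigl(\int_{\text{leaf of }x}\omega^{n-r}\Bigr)\,T^r(dx)\le N\int_PT^r\wedge\omega^{n-r}<\infty .$$
So almost every leaf through $\Sigma$ has finite volume. Such a leaf contains only finitely many plaques of any small chart, and is therefore closed in $P^\circ$. By Bishop's theorem [Bis64], its closure in $P$ is a subvariety.

Algebraic leaves thus cover a set of positive measure. The Chow scheme has countably many components, so some family of algebraic leaves dominates $P$. This family defines the map. ∎

**Lemma 2.4** (Non-vanishing). *Let $f:P\to S$ be a surjective morphism of projective manifolds with connected fibres, and let $r=\dim S$. Let $L$ be a line bundle on $P$ with a continuous metric of curvature $T\ge0$. If $T^r\ne0$ and $L$ is torsion on very general fibres, then $\kappa(L)\ge0$.*

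*Proof.* By countability and semicontinuity, a multiple of $L$ is trivial on the generic fibre. After flattening, we may assume that $P$ is normal, $S$ is smooth and $f$ is equidimensional.

Write $L\sim_{\mathbb Q}f^*A+V$, where $V\ge0$ is vertical and, over each prime divisor of $S$, omits at least one component of the preimage. Since $L$ is nef, $V$ is $f$-nef. Zariski's lemma, applied after cutting down to a surface over a curve, gives $V=0$. So $A$ is nef. The assumption $T^r\ne0$ gives $L^r\not\equiv0$, hence $A^r>0$, and $A$ is big. ∎

### 2.3. Harmonic maps to spaces of norms

Let $K$ be $\mathbb C$ or a non-archimedean local field, and let $G=\mathrm{GL}_r(K)$. Let $Y$ be the space of Hermitian, respectively ultrametric, norms on $K^r$. This is a symmetric space, respectively the extended Bruhat–Tits building. It is a proper CAT(0) space on which $G$ acts properly and cocompactly. Fix a point $o\in Y$.

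**Fact 2.5** ([GS92], [KS93, §§1–2], [KS97, §3]). *For maps from Riemannian domains to $Y$, the following holds.*

1. *Energy is lower semicontinuous under $L^2$-convergence. A family with locally bounded energy is precompact in $L^2_{\rm loc}$ modulo $G$.*
2. *A finite-energy map $u$ on a ball $B$ has a unique harmonic replacement $u^B$ with the same trace, and $\int_Bd(u,u^B)^2\le C_B\,\bigl(E(u)-E(u^B)\bigr)$.*
3. *Harmonic maps are locally Lipschitz, and the squared distance between two of them is subharmonic. An $L^2_{\rm loc}$-limit of harmonic maps is harmonic, and the convergence is locally uniform.* ∎

**Fact 2.6** ([GS92, Thm. 6.4]). *Let $h$ be a harmonic map to a building $Y$ as above. Away from a closed set of Hausdorff codimension at least two, $h$ maps locally into an apartment. On each relatively compact domain there are Lipschitz functions $0\le\psi_i\le1$ that vanish near this singular set, converge to $1$ on its complement, and satisfy $\int|\nabla dh|\,|d\psi_i|\to0$.* ∎

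Every probability measure on $Y$ has a $G$-equivariant *centre*. To define it, take the least integer $R$ for which some ball of radius $R$ has mass greater than $1/2$. The midpoints of all such balls form a bounded set, and we take its circumcentre.

## 3. Transverse vector fields from recurrent leaves

### 3.1. Setup and notation

**Setting 3.1.** Let $W$ be a complex manifold and $\Lambda$ a group acting holomorphically on $W$. Assume that $\Lambda$ preserves a regular holomorphic foliation $\mathcal F$ of positive codimension and a continuous pseudo-metric $\delta$. Let $\mathcal S$ be a set of real-analytic maps from $W$ to a Euclidean space. Assume the following.

- **(a)** We have $\delta(x,y)=0$ if and only if $s(x)=s(y)$ for all $s\in\mathcal S$. The real tangent bundle of $\mathcal F$ is $\bigcap_{s\in\mathcal S}\ker ds$.
- **(b)** If $g_j\in\Lambda$ and $\delta(g_jx,x)\to0$ uniformly on some non-empty open set, then $\delta(g_jx,x)\to0$ locally uniformly on $W$.

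A *slice* is a holomorphically embedded ball $\Sigma$, transverse to $\mathcal F$, such that $\delta$ is a metric on its compact closure. By (a), every point is the centre of a slice. For each slice we fix a concentric ball $\Sigma'$ with $3\operatorname{diam}_\delta\Sigma'<\delta(\Sigma',\partial\Sigma)$.

An element $g\in\Lambda$ *induces* a holomorphic map $\varphi$ from an open subset of $\Sigma$ to $\Sigma$ if $\delta(gx,\varphi(x))=0$ for all $x$ in that subset. Induced maps are determined by $g$, preserve $\delta$, and are compatible with composition. A *return map* is an induced map $\Sigma'\to\Sigma$ whose image meets $\Sigma'$.

### 3.2. Return maps

**Lemma 3.2** (Continuation). *Suppose that $\delta(gx_0,\Sigma')\le\operatorname{diam}_\delta\Sigma'$ for some $x_0\in\Sigma'$, and that $g$ induces a map on a non-empty open subset of $\Sigma'$. Then $g$ induces a map on all of $\Sigma'$, with values in the compact set $C=\{y\in\Sigma:\delta(y,\Sigma')\le2\operatorname{diam}_\delta\Sigma'\}$.*

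*Proof.* Let $O\subseteq\Sigma'$ be the largest open set on which $g$ induces a map $\varphi$. The triangle inequality gives $\varphi(O)\subseteq C$. Let $z\in\overline O\cap\Sigma'$. As $x\to z$ in $O$, the points $\varphi(x)$ converge to the unique $w\in C$ with $\delta(gz,w)=0$.

By (a), some finite tuple $\mathbf s$ of members of $\mathcal S$ immerses $\Sigma$ at $w$. Let $\rho$ be a real-analytic local left inverse of $\mathbf s|_\Sigma$. Then $\varphi'=\rho\circ\mathbf s\circ g$ is real-analytic on a small ball around $z$, and agrees with $\varphi$ on a non-empty open subset of that ball. By the identity theorem, $\varphi'$ is holomorphic and satisfies $s\circ\varphi'=s\circ g$ for all $s\in\mathcal S$. Hence $z\in O$. ∎

**Lemma 3.3.**

1. *If $x,x'\in\Sigma'$ and $gx$ lies on the leaf of $x'$, then $g$ induces a return map that sends $x$ to $x'$.*
2. *Every sequence of return maps has a subsequence $(\varphi_j)$ such that the germs $\varphi_j^{-1}\circ\varphi_{j+1}$ at the centre extend to return maps converging to the identity.*

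*Proof.* In (1), the holonomy along a leafwise path from $gx$ to $x'$ gives an induced germ, and Lemma 3.2 applies.

In (2), choose a convergent subsequence by Montel's theorem. The limit preserves $\delta$, so it is injective. Therefore $\varphi_j^{-1}\circ\varphi_{j+1}$ is defined on a fixed small ball and converges to the identity there. Conclude by Lemma 3.2 and Vitali's theorem. ∎

### 3.3. Construction of vector fields

A *transverse field* is a holomorphic section of $T_W/T_{\mathcal F}$ that is locally pulled back from slices. Let $\mathfrak k$ be the set of transverse fields on $W$ whose local flows on slices preserve $\delta$.

**Lemma 3.4.** *The set $\mathfrak k$ is a finite-dimensional real representation of $\Lambda$.*

*Proof.* It is clearly $\Lambda$-invariant, and it is a vector space by the Trotter formula. Suppose that $\xi\in\mathfrak k$ has zero $1$-jet at the centre of a slice. Its flow preserves the component through the centre of a small $\delta$-ball, which is a bounded domain. The flow fixes the centre with derivative the identity, so it is trivial by Cartan's uniqueness theorem. Hence $\xi=0$ on $W$, and $\mathfrak k$ embeds into the space of $1$-jets. ∎

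**Proposition 3.5** (Recurrence gives a global field). *Suppose that elements $g_j\in\Lambda$ induce return maps $\varphi_j\ne\mathrm{id}$ on some slice, with $\varphi_j\to\mathrm{id}$. After passing to a subsequence, there are integers $n_j\to\infty$ and a nonzero $\xi\in\mathfrak k$ with the following property. Near the centre of any slice in $W$, the elements $g_j$ induce maps $\varphi_j$ for $j\gg0$, and*
$$n_j(\varphi_j-\mathrm{id})\to\xi,\qquad \varphi_j^{\lfloor tn_j\rfloor}\to\exp(t\xi)\quad\text{for small }t\ge0 .$$

*Proof.* **Step 1: Propagation.** Since $\delta$ vanishes along leaves, (b) shows that $\delta(g_jx,x)\to0$ locally uniformly on $W$. Consider the points $w\in W$ such that, for all $j\gg0$, the element $g_j$ induces a map on a fixed neighbourhood of $w$ in a slice. They form a non-empty open set, which is closed by Lemma 3.2. So it is all of $W$.

**Step 2: Iterates.** Let $B_0$ be a small closed ball around the centre of the given slice, and set $|g|=\sup_{B_0}\delta(gx,x)$. This function is subadditive on $\Lambda$.

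Let $\Sigma$ be any slice and $B\subset\Sigma'$ a closed concentric ball. By (b), an element $g$ with $|g|$ small moves every point of $\Sigma'$ by a small $\delta$-distance. By induction and Lemma 3.2, there is therefore an $\eta_B>0$ with the following property. If $j\gg0$ and $|g_j^k|\le\eta_B$ for all $k\le n$, then these powers induce maps on $\Sigma'$. By Cauchy's estimates, we may also assume that their derivatives are within $1/2$ of the identity on a ball containing $B\cup\varphi_j(B)$. Summing the terms $\varphi_j^k(\varphi_j(x))-\varphi_j^k(x)$ gives
$$\tfrac n2\,|\varphi_j-\mathrm{id}|\le|\varphi_j^n-\mathrm{id}|\le\tfrac{3n}2\,|\varphi_j-\mathrm{id}|\qquad\text{on }B.\tag{3.1}$$

**Step 3: End of proof.** Let $n_j$ be the largest $n$ such that $|g_j^k|\le\eta_{B_0}$ for all $k\le n$. It is finite by (3.1). Subadditivity gives $n_j\to\infty$ and $|g_j^{n_j}|\ge\eta_{B_0}/2$ for $j\gg0$. By (3.1), the numbers $n_j\sup_{B_0}|\varphi_j-\mathrm{id}|$ are bounded above and bounded away from zero.

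Given another ball $B$, Inequality (3.1) on $B_0$ provides $\tau>0$ such that $|g_j^k|\le\eta_B$ for all $k\le\tau n_j$. Applying (3.1) on $B$, we see that $n_j(\varphi_j-\mathrm{id})$ is bounded there as well.

Montel's theorem and a diagonal argument give limits on a countable family of slices whose foliation charts cover $W$. These limits transform as vector fields, so they define a transverse field $\xi\ne0$. Euler's method gives the assertion about the flow, and this assertion implies $\xi\in\mathfrak k$. ∎

## 4. The untwisting theorem

### 4.1. Twisted sections

Let $L$ be a line bundle on a projective manifold $P$, and let $\Gamma=\pi_1(P)$. Let $E$ be the total space of the pull-back of $L^{-1}$ to $\widetilde P$. We identify the Fréchet space $\mathcal H=H^0(\widetilde P,L)$ with the holomorphic functions on $E$ that are linear on fibres. Fix $0<p<\infty$ and put $q=\min(p,1)$, so that $\|\cdot\|^q$ is subadditive on $L^p$.

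**Definition 4.1.** A nonzero *$L^p$-twisted section* of $L$ is a $\sigma$-finite Borel measure $\nu$ on $\mathcal H$, not concentrated at $0$, with the following properties.

1. For every compact set $C\subset E$, we have $\int\sup_C|s|^p\,d\nu(s)<\infty$.
2. The evaluation map $F:E\to L^p(\nu)$, given by $F(x)(s)=s(x)$, satisfies $\|\sum c_iF(\gamma x_i)\|=\|\sum c_iF(x_i)\|$ for all $\gamma\in\Gamma$ and all finite linear combinations.

A twisted section of a vector bundle $\mathcal V$ is a twisted section of $\mathcal O(1)$ on $\mathbb P(\mathcal V)$.

Condition (2) says that $\Gamma$ acts isometrically on the closed span $\mathcal B$ of $F(E)$, with $F$ equivariant. There are two basic examples. One is a $\Gamma$-invariant measure satisfying (1). The other is a holomorphic section $\sigma$ of $L$ with coefficients in a unitary Hilbert local system. In that case $p=2$, and $\nu$ is the sum of the Dirac measures at the nonzero coordinates of $\sigma$ in an orthonormal basis.

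We record four elementary properties.

- **(T1)** For any measurable family $(s_\omega)$ in $\mathcal H$ satisfying (1), the function $\int|s_\omega|^p\,d\omega$ is continuous and its logarithm is psh. The sub-mean inequality gives $\int\sup_C|s_\omega|^p\le\mathrm{const}\cdot\sup_{C'}\int|s_\omega|^p$ for any compact neighbourhood $C'$ of $C$.
- **(T2)** A linear relation among vectors $F(x_i)$ holds if and only if it holds among the numbers $s(x_i)$ for all $s\in\mathcal S:=\operatorname{supp}\nu$.
- **(T3)** For every non-empty open set $O\subseteq E$, the set $F(O)$ spans a dense subspace of $\mathcal B$. Indeed, difference quotients and Taylor series of $F$ converge in $L^p$ by dominated convergence, and $E$ is connected.
- **(T4)** The closed span $\mathcal L\subseteq\mathcal H$ of $\mathcal S$ is $\Gamma$-invariant. Indeed, a continuous functional on $\mathcal H$ is given by a compactly supported measure. Approximating that measure by Riemann sums, we see from (2) that $\Gamma$ preserves the $L^p(\nu)$-norm of the functional. So $\Gamma$ preserves the annihilator of $\mathcal S$.

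The *rank* of $\nu$ is the generic rank of the family of meromorphic functions $s/s'$, for nonzero $s,s'\in\mathcal L$. Since $\pi_1(\mathbb P(\mathcal V))=\pi_1(X)$, Theorem 1.3 is a consequence of the following statement.

**Theorem 4.2** (Untwisting for line bundles). *If $\pi_1(P)$ is linearly finite and $L$ has a nonzero $L^p$-twisted section, then $\kappa(L)\ge0$.*

### 4.2. Proof of Theorem 4.2

We argue by contradiction, and choose a counterexample $(P,L,\nu)$ of minimal rank $r$.

#### Step 1: Setup

By (T4), the base ideal of $\mathcal L$ descends to a coherent ideal on $P$. Resolve it and subtract the fixed divisor from $L$. This gives a counterexample with the same group and rank, so we may assume that $\mathcal L$ has no base points. Then $\|F\|$ defines a continuous metric on $L$, of curvature $T\ge0$.

The forms $s\,ds'-s'\,ds$ define a foliation $\mathcal F$ of codimension $r$ on $P$. Let $P^\circ$ be the Zariski-open set where they have rank $r$. On $P^\circ$, the current $T$ is locally pulled back from transversals.

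**Claim 4.3.** *There is a transversal $\Sigma_P\subset P^\circ$ on which $T$ dominates a positive form.*

*Proof.* Choose $s_0,\dots,s_r\in\mathcal S$ and a point at which none of them vanishes and the ratios $s_i/s_0$ are transverse coordinates. Let $A\subset\mathcal H$ be a union of small neighbourhoods of the $s_i$. Each of these has finite, positive measure.

In a local trivialisation, $\psi=\log\int_A|s|^p\,d\nu$ is smooth near the point. Its Levi form is the variance of $\partial\log|s|^p$ for the probability measure $e^{-\psi}|s|^p\,\nu|_A$, so it is positive in transverse directions. We have $\log\|F\|^p=\log(e^\psi+e^{\psi'})$, where $\psi'$ is psh and locally bounded above. Hence $T\ge c\cdot dd^c\psi$ near the point, for some $c>0$. ∎

Let $W\subset E$ be the complement of the zero section over the preimage of $P^\circ$. Put
$$\Lambda=\Gamma\times S^1,\qquad\delta(x,y)=\|F(x)-F(y)\|^q,\qquad T_{\widehat{\mathcal F}}=\bigcap_{s\in\mathcal S}\ker ds .$$
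These data satisfy Setting 3.1. Condition (a) follows from (T2). For (b), the functions $\log\|F\circ g_j-F\|$ are psh and locally uniformly bounded above. If they tend to $-\infty$ on an open set, then they do so locally uniformly on $W$.

The point $[F]\in\mathbb P(\mathcal B)$ is constant along the leaves of $\mathcal F$ in $\widetilde P$. The leaves of $\widehat{\mathcal F}$ are the lifts of these leaves on which $F$ itself is constant.

#### Step 2: Recurrence gives a non-vertical field

Lift $\Sigma_P$ to $\widetilde P$, with coordinate $z$. Choose a fibre coordinate $u$ with $\|F(0,1)\|=1$, and a slice $\Sigma$ centred at $(z,u)=(0,1)$. Since $F$ is linear on fibres, every return map has the form
$$\varphi(z,u)=\bigl(\bar\varphi(z),\,a(z)\,u\bigr).$$

**Claim 4.4.** *Only finitely many maps $\bar\varphi$ occur.*

The proof occupies Steps 2–4. Suppose that infinitely many occur. Lemma 3.3 gives return maps $\varphi_j\to\mathrm{id}$ with $\bar\varphi_j\ne\mathrm{id}$. After composing with elements of $S^1$ that tend to $1$, we may assume that $a_j(0)>0$. Let $g_j$, $n_j$ and $\xi\ne0$ be as in Proposition 3.5.

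The field $\xi$ is not tangent to the fibres of $E$. Otherwise $\xi=b(z)\,u\partial_u$, with $b$ holomorphic and $b(0)$ real. Its flow preserves $\|F\|$, so $\operatorname{Re}b=0$. This would force $b=0$.

By Lemma 3.4 and linear finiteness, $\xi$ is invariant under a subgroup $\Gamma'\subseteq\Gamma$ of finite index.

#### Step 3: Approximate eigensections

The isometries of $\mathcal B$ given by $g_j^{\lfloor tn_j\rfloor}$ converge on the image under $F$ of an open set. By (T3), they converge strongly. Their limits form a semigroup $(U_t)_{t\ge0}$ of linear isometries. Near any point of $W$, and for small $t$, it satisfies
$$U_tF(x)=F(\exp(t\xi)x).\tag{4.1}$$
Since $\xi$ is $\Gamma'$-invariant, (4.1) and (T3) show that each $\gamma\in\Gamma'$ commutes with $U_t$ for small $t$, and therefore for all $t$.

Consider the space of continuous, fibrewise linear, $\Gamma'$-equivariant maps $H:E\to\mathcal B$, with the complete quasi-norm $\sup\|H\|/\|F\|$. Let $\mathcal A$ be the closed span of the maps $U_tF$ in this space. Each $U_t$ acts isometrically on $\mathcal A$. Equation (4.1) holds for all $H\in\mathcal A$, on a fixed ball $O\subset\Sigma$ and for $t$ in a fixed interval $[0,t_0]$.

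Each $U_tF$ is a locally uniform limit of maps $F\circ g$ with $g\in\Lambda$. By (T1) and (T4), every element of $\mathcal A$ is therefore given by a measurable family of sections in $\mathcal L$. A nonzero element thus defines a twisted section for $\Gamma'$.

The operator $U=U_t$ has an approximate eigenvalue on $\mathcal A$. Suppose not, so that $U-\lambda$ is bounded below for every $\lambda\in\mathbb C$. By Neumann series, the set of $\lambda$ for which $U-\lambda$ is invertible is non-empty, open and closed. For each $x$, the function $\lambda\mapsto\log\|((U-\lambda)^{-1}F)(x)\|$ is then subharmonic on $\mathbb C$ and tends to $-\infty$ at infinity. This forces $F=0$, which is absurd.

Approximate eigenvalues of an isometry have modulus one. We may therefore choose $H_k\in\mathcal A$ of norm one and $\lambda_k\in S^1$ with $\|U_{1/k}H_k-\lambda_kH_k\|^q\le k^{-2}$. Then
$$\|U_{m/k}H_k-\lambda_k^mH_k\|^q\le m\,k^{-2}\qquad\text{for all }m\ge1.\tag{4.2}$$

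#### Step 4: A section of smaller rank

Let $\nu_k$ be the measure on $\mathcal L$ defined by $H_k$, and let $(C_i)_{i\ge1}$ be a compact exhaustion of $E$. By (T1), there are constants $c_i$ with $\int\sup_{C_i}|s|^p\,d\nu_k\le c_i$ for all $k$. Put
$$N(s)^p=\sum_i2^{-i}c_i^{-1}\sup_{C_i}|s|^p .$$
Replace $\nu_k$ by the image of $N^p\nu_k$ under $s\mapsto s/N(s)$. This does not change the $L^p$-norm of any finite combination of evaluations. The new measures have mass at most one and live on $\{s\in\mathcal L:N(s)\le1\}$, which is compact by Montel's theorem.

Let $\nu_\infty$ be a weak limit, with evaluation map $F_\infty$. Norms of combinations of evaluations converge, locally uniformly in the points involved. So $\nu_\infty$ satisfies Definition 4.1 for $\Gamma'$. It is not concentrated at zero, because $\sup\|H_k\|/\|F\|=1$ and $\Gamma'$ acts cocompactly on $\widetilde P$.

By (4.2), for each $t\in[0,t_0]$ there is a scalar $\lambda(t)\in S^1$ with $F_\infty(\exp(t\xi)x)=\lambda(t)F_\infty(x)$ on $O$. Ratios of sections in $\operatorname{supp}\nu_\infty$ are thus annihilated by $\xi$. They are also constant along $\mathcal F$. Since $\xi$ is not vertical, $\nu_\infty$ has rank less than $r$.

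The Iitaka dimension is unchanged on the finite étale cover defined by $\Gamma'$. We have found a counterexample of smaller rank, and Claim 4.4 follows.

#### Step 5: End of proof

Shrink $\Sigma_P$ so that each of its points has a lift to $\Sigma'$ with $\|F\|=1$. Suppose that $z,z'\in\Sigma_P$ lie on the same leaf in $P^\circ$, and let $x,x'$ be such lifts. For a suitable $g\in\Gamma\times S^1$, the point $gx$ lies on the $\widehat{\mathcal F}$-leaf of $x'$. By Lemma 3.3, we have $z'=\bar\varphi(z)$ for a return map $\varphi$.

Claims 4.3 and 4.4 now allow us to apply Lemma 2.3. After blowing up, $\mathcal F$ is induced by a morphism $f:P\to S$ with connected fibres, where $S$ is a projective manifold of dimension $r$.

Let $S^\circ$ be a dense Zariski-open set over which $f$ is smooth, and let $Z$ be a fibre over $S^\circ$. The image $\Gamma_Z$ of $\pi_1(Z)$ in $\Gamma$ is normal, because $\pi_1(f^{-1}S^\circ)$ surjects onto $\Gamma$.

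For $\gamma\in\Gamma_Z$ and $x\ne0$ over $S^\circ$, we have $F(\gamma x)=\chi(\gamma,x)F(x)$. The function $\chi(\gamma,\cdot)$ is holomorphic of modulus one, hence constant. So $\Gamma_Z$ acts on $\mathcal B$ through a unitary character $\chi$, which is invariant under conjugation by $\Gamma$. The restriction $L|_Z$ is the flat line bundle defined by $\chi^{\pm1}$.

Thus $\chi$ belongs to the monodromy-invariant subgroup of $\operatorname{Hom}(H_1(Z,\mathbb Z),S^1)$. This is a compact Lie group with Lie algebra $H^1(Z,\mathbb R)^{\pi_1(S^\circ)}$. By Deligne's invariant cycle theorem [Del71, Thm. 4.1.1], the latter is the image of $H^1(P,\mathbb R)=0$. So $\chi$ has finite order.

Lemma 2.4 and Claim 4.3 give $\kappa(L)\ge0$, a contradiction. ∎

### 4.3. Consequences for symmetric differentials

**Corollary 4.5.** *Let $X$ be a projective manifold without nonzero symmetric differentials. Then no line bundle $\mathcal O(k)$ on $\mathbb P(\Omega^1_X)$ with $k\ge1$ has a nonzero $L^p$-twisted section, and $\pi_1(X)$ has property (T).*

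*Proof.* The first assertion follows from Theorems 2.1 and 4.2. If property (T) fails, take the harmonic form of Fact 2.2 for a Kähler metric, and complexify the coefficients. The $(1,0)$-part of the form is nonzero because the form is real, and it is holomorphic by the Kähler identities. It is therefore an $L^2$-twisted section of $\mathcal O(1)$. ∎

## 5. Invariant measures on spaces of harmonic maps

Let $X$ be a projective manifold of dimension $n$ with a Fubini–Study form $\omega$, and let $\Gamma=\pi_1(X)$. Take $G$ and $Y$ as in Section 2.3. Let $\mathcal M$ be the space of harmonic maps $\widetilde X\to Y$, with the topology of locally uniform convergence. The group $\Gamma$ acts on $\mathcal M/G$ by precomposition.

**Theorem 5.1** (Vanishing of random harmonic maps). *Assume that $X$ has no nonzero symmetric differentials. Let $\mathbf P$ be a $\Gamma$-invariant probability measure on $\mathcal M/G$, with expectation $\mathbf E$. If $\mathbf E\int_C|dh|^2<\infty$ for all compact sets $C$, then almost every $h$ is constant.*

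Fix a non-negative function $\chi\in C_c^\infty(\widetilde X)$ with $\sum_\gamma\chi\circ\gamma=1$. The integral of $d\chi$ or $dd^c\chi$ against any $\Gamma$-invariant, locally integrable form vanishes.

### 5.1. Proof of Theorem 5.1: Pluriharmonicity

We first show that almost every $h$ is pluriharmonic. This is automatic if $n=1$, so let $n\ge2$.

*The archimedean case.* A map $h$ is a Hermitian metric on the trivial flat bundle. It decomposes the flat connection as $\nabla+\theta+\theta^*$, with $\nabla$ unitary and $\theta$ of type $(1,0)$. Scale the metric of $Y$ so that $|dh|=|\theta+\theta^*|$, and put $\kappa_h=i\operatorname{tr}(\theta\wedge\theta^*)$. The Siu–Sampson formula [Sam86, Lou20] states that
$$dd^c\kappa_h\wedge\omega^{n-2}=Q_h\,\omega^n,\qquad Q_h\ge0,$$
where $Q_h$ vanishes identically if and only if $\nabla^{0,1}\theta=0$ and $\theta\wedge\theta=0$. Since $\mathbf E\kappa_h$ is invariant and locally integrable,
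$$\mathbf E\int\chi\,Q_h\,\omega^n=\int dd^c\chi\wedge\mathbf E\kappa_h\wedge\omega^{n-2}=0 .$$
So almost every $h$ defines a harmonic Higgs bundle on $\widetilde X$. Put $\sigma_k(h)=\operatorname{tr}\theta^k\in H^0(\widetilde X,\operatorname{Sym}^k\Omega^1)$.

*The non-archimedean case.* On the regular set, write $h=(u_1,\dots,u_r)$ in the standard coordinates of an apartment. These harmonic functions are well defined up to permutation and additive constants. Put
$$\beta_h=\sum_ad^cu_a\wedge dd^cu_a\wedge\omega^{n-2}.$$
The forms $dd^cu_a$ are primitive, so $d\beta_h=-Q_h\,\omega^n$ with $Q_h=c\sum|dd^cu_a|^2$ and $c>0$. Moreover, $|\beta_h|\le\mathrm{const}\cdot|dh|\,Q_h^{1/2}$.

Apply Stokes' theorem to $\psi_i\phi^2\beta_h$, where $\phi$ is a test function and $\psi_i$ is as in Fact 2.6. The term containing $d\psi_i$ tends to zero. The Cauchy–Schwarz inequality then gives
$$\int\phi^2Q_h\le\mathrm{const}\int|d\phi|^2|dh|^2 .$$
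Hence $\mathbf E|\beta_h|$ is locally integrable. Applying Stokes' theorem to $\psi_i\chi\beta_h$, we obtain
$$\mathbf E\int\chi\,Q_h\,\omega^n=\int d\chi\wedge\mathbf E\beta_h=0 .$$
So the $u_a$ are almost surely pluriharmonic. The holomorphic tensors $\sigma_k(h)=\sum_a(\partial u_a)^k$ are locally bounded. They extend across the singular set, which has vanishing $(2n-1)$-dimensional Hausdorff measure.

### 5.2. Proof of Theorem 5.1: Reduction to nilpotent Higgs fields

In both cases $|\sigma_k(h)|\le\mathrm{const}\cdot|dh|^k$. The law of $\sigma_k(h)$ is therefore a $\Gamma$-invariant measure which, by the sub-mean inequality, satisfies Definition 4.1(1) for $p=2/k$. By Corollary 4.5, all $\sigma_k(h)$ vanish almost surely. This finishes the non-archimedean case.

In the archimedean case, $\theta(v)$ is almost surely nilpotent for every tangent vector $v$. Let $v$ be a local holomorphic vector field and $w$ a tangent vector. Hitchin's equation and $[\theta(v),\theta(w)]=0$ give
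$$\partial_w\partial_{\bar w}|\theta(v)|^2=|\nabla_w(\theta(v))|^2+\bigl|[\theta(w)^*,\theta(v)]\bigr|^2.\tag{5.1}$$
A normal nilpotent matrix is zero. By compactness, $|[A^*,A]|\ge c_r|A|^2$ for all nilpotent $r\times r$ matrices $A$. Equation (5.1) and the Ahlfors–Schwarz lemma, applied on discs in $\widetilde X$, then bound $|\theta|$ by a constant independent of $h$.

It follows that $\operatorname{supp}\mathbf P$ is compact, and that its members are pluriharmonic with nilpotent $\theta$ and uniformly bounded derivatives. Let $\mathcal S\subseteq\mathcal M$ be its preimage. The form $\kappa=\mathbf E\kappa_h$ descends to a smooth, closed, semipositive form on $X$. We write $\kappa(v)=\mathbf E|\theta(v)|^2$, and assume for contradiction that $\kappa\ne0$.

### 5.3. Proof of Theorem 5.1: Algebraicity of the null foliation

The matrix entries of the fields $\theta$, for $h\in\mathcal S$, generate a coherent subsheaf of $\Omega^1_X$ of some rank $\ell\ge1$. On a dense Zariski-open set $X^\circ$, it defines a regular foliation $\mathcal F$ with $T_{\mathcal F}=\ker\kappa$. Being closed, $\kappa$ is locally pulled back from transversals.

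Let $W\subseteq\widetilde X$ be the preimage of $X^\circ$, let $\Lambda=\Gamma$, and put $\delta(x,y)=\mathbf E\,d(h(x),h(y))$. View $Y$ inside the space of Hermitian matrices.

**Claim 5.2.** *These data satisfy Setting 3.1.*

*Proof.* The maps in $\mathcal S$ are real-analytic. If $\theta(v)+\theta(v)^*=0$, then $\theta(v)$ is normal and hence zero. This gives (a).

For (b), let $O$ be a ball on which $\delta(\gamma_jx,x)\to0$, and let $C$ be compact. Then $\int_Od(h\circ\gamma_j,h)\to0$ in $L^1(\mathbf P)$. For pairs of uniformly Lipschitz harmonic maps, smallness of $\int_Od(h',h)$ forces smallness of $\sup_Cd(h',h)$, by compactness modulo $G$ and the identity theorem. So $\sup_Cd(h\circ\gamma_j,h)\to0$ in probability.

This supremum is at most $\mathrm{const}\cdot\bigl(1+\int_Od(h\circ\gamma_j,h)\bigr)$. It is therefore uniformly integrable, and tends to zero in $L^1(\mathbf P)$. ∎

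**Claim 5.3.** *A slice has only finitely many return maps.*

*Proof.* Otherwise, Lemma 3.3 and Proposition 3.5 give $g_j$, $n_j$ and $\xi\ne0$. By Theorem 2.1 and Lemma 3.4, the field $\xi$ is invariant under the fundamental group of a finite étale cover $X'\to X$.

The functions $n_j^2\,\mathbf E\,d(h(g_jx),h(x))^2$ are psh on all of $\widetilde X$, by Fact 2.5(3) applied on holomorphic discs. On slices we have $h(g_jx)=h(\varphi_j(x))$. So these functions converge locally uniformly on $W$ to
$$\mathbf E|\theta(\xi)+\theta(\xi)^*|^2=2\kappa(\xi).$$
Every point of $\widetilde X$ has a neighbourhood swept out by holomorphic discs whose boundaries lie in a compact subset of $W$. By the maximum principle, $\kappa(\xi)$ is locally bounded near $\widetilde X\setminus W$.

Hence $\kappa(\xi)$ extends to a psh function on the compact manifold $X'$, and is constant. By (5.1), $\theta(\xi)$ is almost surely normal, hence zero. This gives $\xi=0$, a contradiction. ∎

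By Lemma 3.3(1), a small transversal meets each leaf in $X^\circ$ in a bounded number of points. Lemma 2.3, with $T=\kappa$, shows that $\mathcal F$ is induced by a rational map $f:X\dashrightarrow S$ with irreducible general fibres. We may take $S$ to be a projective manifold of dimension $\ell$.

### 5.4. Proof of Theorem 5.1: End of proof

The space $\mathbb P(\Omega^1_X)$ parametrises tangent lines. The entries of the fields $\theta$, evaluated on $\mathcal O(-1)$, generate a coherent ideal on it. Let $\pi:P\to\mathbb P(\Omega^1_X)$ resolve this ideal and the rational map to $\mathbb P(\Omega^1_S)$ given by $df$. Write $D$ for the resulting divisor, and put $L=\pi^*\mathcal O(1)\otimes\mathcal O(-D)$.

Let $e$ be a local equation of $D$ and $v$ a local generator of $\pi^*\mathcal O(-1)$. The sections $\theta(v)/e$ are holomorphic, vary continuously with $h$, and have no common zero. So $\kappa(v)/|e|^2$ is continuous and positive, and defines a continuous metric on $L$.

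To compute its curvature $T$, regard $A=\theta(v)$ as a holomorphic section over the total space of $T_X$. Let $\zeta$ be a tangent vector to this total space, with image $w$ in $T_X$. As in (5.1), and with norms taken in $L^2(\mathbf P)$,
$$\partial_\zeta\partial_{\bar\zeta}\log\|A\|^2=\frac{\|\nabla_\zeta A\|^2\|A\|^2-|\langle\nabla_\zeta A,A\rangle|^2}{\|A\|^4}+\frac{\|[\theta(w)^*,A]\|^2}{\|A\|^2}.\tag{5.2}$$
In particular, $T\ge0$.

**Claim 5.4.** *We have $T^{2\ell-1}\ne0$.*

*Proof.* We follow [BKT13, Lem. 1.4]. On a tangent space of a transversal, equipped with the metric $\kappa$, consider
$$R(a,b,c,d)=\mathbf E\operatorname{tr}\bigl([\theta(a),\theta(b)^*]\,[\theta(c),\theta(d)^*]\bigr).$$
The matrices $\theta(a)$ commute, so the Jacobi identity gives $R$ the symmetries of a Kähler curvature tensor. In particular, $R(v,v,w,w)=\|[\theta(w)^*,\theta(v)]\|^2$.

By nilpotency, $R(v,v,v,v)$ has a positive minimum $c$ on the unit sphere. Let $v$ attain it, and let $w\perp v$ be a unit vector. The first variation gives $R(v,v,v,w)=0$. The second variation along $v+\varepsilon e^{i\phi}w$, averaged over $\phi$, gives $R(v,v,w,w)\ge c/2$. So the Hermitian form $R(v,v,\cdot,\cdot)$ is positive definite.

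At this vector $v$, the second term of (5.2) is positive whenever $w\ne0$ is tangent to the transversal. If $w=0$, the first term is positive unless $\zeta$ is proportional to $v$. Hence $T$ is positive definite at $[v]$ on the projectivised tangent bundle of the transversal, which has dimension $2\ell-1$. ∎

Let $Z$ be the fibre of $P\to\mathbb P(\Omega^1_S)$ over a general point $[u]$. It is irreducible, being birational to an affine bundle over a general fibre of $f$. The condition $df(v)=u$ defines a rational section $v$ of $L^{-1}|_Z$.

The norm of this section is constant, because $\kappa$ is holonomy-invariant. Since the metric is continuous, the section has neither zeros nor poles. So $L|_Z$ is trivial, and Lemma 2.4 gives a nonzero section of a power of $L$. This is a symmetric differential on $X$, a contradiction. ∎

## 6. Measurable cocycles

### 6.1. Proof of Theorem 1.2

The case $K=\mathbb R$ follows from the case $K=\mathbb C$ by taking real parts of Hermitian forms. We need a measurable map $y:\Omega\to Y$ with $y(\gamma\omega)=\alpha(\gamma,\omega)\,y(\omega)$. We keep the function $\chi$ of Section 5.

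#### Step 1: A minimising sequence

Consider measurable maps $u:\widetilde X\times\Omega\to Y$ such that $u(\gamma x,\gamma\omega)=\alpha(\gamma,\omega)\,u(x,\omega)$ and $u(\cdot,\omega)\in W^{1,2}_{\rm loc}$. Define the energy of $u$ as $\int_\Omega\int_{\widetilde X}\chi\,|du|^2$.

Maps of finite energy exist. Indeed, let $u(x,\omega)$ be the barycentre of the points $\alpha(\gamma,\gamma^{-1}\omega)\,o$, with weights $\chi(\gamma^{-1}x)$. Its local Lipschitz constants lie in $L^2(\Omega)$, because $\alpha$ is square-integrable.

Let $(u_j)$ be a minimising sequence, and let $B\subset\widetilde X$ be a ball whose closure embeds into $X$. Harmonic replacement on all translates of $B$ produces another competitor. By Fact 2.5(2),
$$\int_\Omega\int_Bd(u_j,u_j^B)^2\to0.\tag{6.1}$$

#### Step 2: The limit in law

The laws of $u_j(\cdot,\omega)$ are $\Gamma$-invariant probability measures on the Polish space $L^2_{\rm loc}(\widetilde X,Y)/G$. They are tight, by Markov's inequality and Fact 2.5(1). Pass to a subsequence with a weak limit $\mathbf P$.

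The limit is invariant, and has finite mean energy by lower semicontinuity. The $L^2(B)$-distance to the set of harmonic maps on $B$ is a continuous function. By (6.1) and Fact 2.5(3), the measure $\mathbf P$ is therefore concentrated on harmonic maps. By Theorem 5.1, it is concentrated on constant maps.

Let $y_j(\omega)$ be the barycentre of $u_j(\cdot,\omega)$ on a fixed ball $B$. The point $\alpha(\gamma,\omega)^{-1}y_j(\gamma\omega)$ is its barycentre on $\gamma^{-1}B$. Hence, for every $\gamma$,
$$d\bigl(y_j(\gamma\omega),\,\alpha(\gamma,\omega)\,y_j(\omega)\bigr)\to0\quad\text{in probability.}\tag{6.2}$$

#### Step 3: End of proof

The action $\gamma(\omega,g)=(\gamma\omega,\alpha(\gamma,\omega)g)$ preserves the product of $\mu$ with Haar measure on $\Omega\times G$. For a large constant $R$, put
$$v_j(\omega,g)=\max\{0,\;R-d(y_j(\omega),go)\}.$$
The norms $\|v_j(\omega,\cdot)\|_{L^2(G)}$ are bounded above and bounded away from zero. By (6.2), the vectors $v_j$ are almost invariant.

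By Corollary 4.5, they are asymptotic to invariant vectors $v_j'$. The invariant sets $\Omega_j=\{\omega:v_j'(\omega,\cdot)\ne0\}$ have measure tending to one. For $\omega\in\Omega_j$, push $|v_j'(\omega,g)|^2dg$ forward under $g\mapsto go$, normalise, and take the centre. This gives an equivariant map $\Omega_j\to Y$. Using the least $j$ with $\omega\in\Omega_j$, we obtain $y$. ∎

### 6.2. Proof of Corollary 1.4

Item (1) is contained in Corollary 4.5.

For (2), the derivative cocycle is bounded in a measurable orthonormal frame, so it preserves a measurable field of norms. Poincaré recurrence shows that its Lyapunov exponents vanish. The entropy vanishes by Ruelle's inequality.

For (3), let $\Gamma_1$ be an infinite, finitely generated linear group. By Schur's theorem, it has an element of infinite order. This element becomes unbounded over a suitable local field: use Tits' lemma if one of its eigenvalues is not a root of unity, and $K=\mathbb C$ otherwise. Let $\Xi$ be an $L^2$-coupling of $\Gamma_1$ with a quotient of $\Gamma$.

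Apply Theorem 1.2 to the coupling cocycle, composed with this unbounded representation. We obtain a $\Gamma$-invariant, $\Gamma_1$-equivariant map $\Xi\to Y$. It pushes the finite measure on $\Xi/\Gamma$ to a $\Gamma_1$-invariant measure on $Y$. The centre of this measure is a fixed point, which contradicts unboundedness. ∎

## 7. Proof of the theorem on volume-preserving actions

Suppose that $X$ has no nonzero symmetric differentials. Then $\pi_1(X)$ is linearly finite by Theorem 2.1, and has property (T) by Corollary 4.5. By Theorem 1.2, each of its volume-preserving $C^1$-actions preserves a measurable Riemannian metric. Theorem 1.1 is therefore a consequence of the following proposition.

**Proposition 7.1.** *Let $\Gamma$ be a linearly finite group with property (T). Suppose that it acts by $C^1$-diffeomorphisms on a closed $m$-manifold $M$, preserving a smooth probability density $\mu$ and a measurable Riemannian metric $g$. Then the action has finite image.*

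### 7.1. Setup and notation

Embed $M$ smoothly into a Euclidean space, and let $\exp$ refer to the induced metric. Rescale $g$ so that its volume density is $\mu$.

Let $\widehat M$ be the space of pairs $(x,e)$, where $e:\mathbb R^m\to T_xM$ is a $g$-isometry. The action $\gamma(x,e)=(\gamma x,D_x\gamma\circ e)$ preserves the natural probability measure on $\widehat M$. In particular, the law of $D_x\gamma\circ e$ does not depend on $\gamma$.

For a measurable function $\varepsilon>0$ on $M$ and $\phi\in C_c(\mathbb R^m)$, define a kernel on $\widehat M\times M$ by
$$k^\phi_\varepsilon(x,e,y)=\varepsilon(x)^{-m/2}\,\phi\bigl(e^{-1}\exp_x^{-1}(y)/\varepsilon(x)\bigr)$$
if $y$ is within a fixed small distance of $x$, and by zero otherwise. Since $|\det e|$ is bounded, the norms $\|k^\phi_\varepsilon(x,e,\cdot)\|_{L^2(\mu)}$ are bounded in terms of $\phi$ alone.

### 7.2. Uniform linearisation

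**Claim 7.2.** *Assume that $\varepsilon_j\to0$ in probability, and that $\varepsilon_j\circ\gamma/\varepsilon_j\to1$ in probability for each $\gamma$. Fix $R>0$. Choose $(x,e)\in\widehat M$ at random, choose $v$ uniformly in the ball of radius $R$, and put $y=\exp_x(\varepsilon_j(x)\,ev)$. Then*
$$\frac{\varepsilon_j(\gamma x)}{\varepsilon_j(x)}\to1\qquad\text{and}\qquad\frac{\gamma y-\gamma x}{\varepsilon_j(x)}-D_x\gamma(ev)\to0$$
*in probability, uniformly in $\gamma\in\Gamma$.*

*Proof.* For the first assertion, apply property (T) to the almost invariant functions $\mathbf 1_{[0,1]}(t-\log\varepsilon_j(x))$ on $M\times\mathbb R$.

For fixed $\gamma$, differentiability and bounded convergence give $k^\phi_{\varepsilon_j}\circ\gamma-k^\phi_{\varepsilon_j}\to0$ in $L^2(\widehat M\times M)$. By property (T), this convergence is uniform in $\gamma$. Put
$$v'=(D_x\gamma\circ e)^{-1}\exp_{\gamma x}^{-1}(\gamma y)/\varepsilon_j(\gamma x),$$
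and read $\phi(v')$ as zero where $v'$ is undefined. Changing variables from $y$ to $v$ and using the first assertion, we obtain $\phi(v')-\phi(v)\to0$ in probability, uniformly in $\gamma$.

Apply this to a cut-off function equal to one on the ball, and to its products with the coordinate functions. It follows that $v'-v\to0$. Since $\|D_x\gamma\circ e\|$ is bounded in probability, the second assertion follows. ∎

Let $\Gamma_j$ be the intersection of all subgroups of index at most $j$. Since $\Gamma$ is finitely generated, $\Gamma_j$ is a normal subgroup of finite index.

**Claim 7.3.** *As $j\to\infty$, both $\gamma x-x$ and $D_x\gamma\circ e-e$ tend to zero in probability, uniformly in $\gamma\in\Gamma_j$.*

*Proof.* Take $\varepsilon$ constant. As in the previous proof, $k^\phi_\varepsilon$ is within $o(1)$ of an invariant kernel as $\varepsilon\to0$. An invariant kernel is a Hilbert–Schmidt intertwiner $L^2(M)\to L^2(\widehat M)$. Each of its singular spaces with nonzero singular value is a finite-dimensional representation, and is therefore fixed by $\Gamma_j$ for $j\gg0$. Hence
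$$\lim_{\varepsilon\to0}\ \limsup_{j\to\infty}\ \sup_{\gamma\in\Gamma_j}\bigl\|k^\phi_\varepsilon(\gamma(x,e),y)-k^\phi_\varepsilon(x,e,y)\bigr\|_{L^2}=0 .$$

Put $y=\exp_x(\varepsilon\,ev)$ with $|v|\le1$, and use the same test functions as before. In this iterated limit, $(D_x\gamma\circ e)^{-1}\exp_{\gamma x}^{-1}(y)/\varepsilon-v$ tends to zero in probability. The same is then true of
$$\frac{\gamma x-x}{\varepsilon}+(D_x\gamma\circ e-e)\,v .$$
An affine function of $v$ that is small on most of the unit ball has small coefficients. ∎

### 7.3. End of proof

Assume for contradiction that every $\Gamma_j$ acts non-trivially.

#### Step 1: Choice of scale

The fixed set of $\Gamma_j$ has measure zero. Otherwise, all elements of $\Gamma_j$ have trivial derivative at a density point of that set. Since $\Gamma_j$ is finitely generated with $b_1=0$, Thurston's stability theorem [Thu74] shows that the closed set of fixed points with trivial derivatives is also open. So $\Gamma_j$ would act trivially.

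Let $\mu^j_x$ be the ergodic component of $\mu$ at $x$ for the action of $\Gamma_j$. Extend the norm $g(x)$ to a norm $|\cdot|_x$ on the ambient space, using the Euclidean norm on the normal space. Define
$$\varepsilon_j(x)=\min\bigl\{t\ge0:\ \mu^j_x\{y:|y-x|_x\le t\}\ge2/3\bigr\}.$$
An atom of mass at least $2/3$ is a fixed point of $\Gamma_j$. So $\varepsilon_j>0$ almost everywhere.

By the mean ergodic theorem for a lazy symmetric random walk, there are probability measures $p_k$ on $\Gamma_j$ such that
$$\sum_\gamma p_k(\gamma)\,\delta_{\gamma x}\to\mu^j_x\quad\text{weakly, for almost every }x.\tag{7.1}$$
Together with Claim 7.3, this shows that $\varepsilon_j\to0$ in probability.

For fixed $\gamma\in\Gamma$, normality of $\Gamma_j$ gives $\mu^j_{\gamma x}=\gamma_*\mu^j_x$. Since $D_x\gamma$ is a $g$-isometry, it follows that $\varepsilon_j\circ\gamma/\varepsilon_j\to1$ in probability. So Claim 7.2 applies.

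#### Step 2: Displacements at this scale

For $\gamma\in\Gamma_j$, put $V_{j,\gamma}(x)=(\gamma x-x)/\varepsilon_j(x)$. We have $\mu^j_{\gamma x}=\mu^j_x$, so the two balls that define $\varepsilon_j(x)$ and $\varepsilon_j(\gamma x)$ intersect. The first assertion of Claim 7.2 then gives
$$\lim_{R\to\infty}\ \limsup_{j\to\infty}\ \sup_{\gamma\in\Gamma_j}\mu\{|V_{j,\gamma}|>R\}=0.\tag{7.2}$$

On the other hand, the open set $\{y:|y-x|_x>\varepsilon_j(x)/2\}$ has $\mu^j_x$-measure at least $1/3$. By (7.1) and Fatou's lemma, there are elements $\gamma_j\in\Gamma_j$ and a constant $c>0$ with
$$\mu\{|V_{j,\gamma_j}|\ge c\}\ge1/5\qquad\text{for all }j.\tag{7.3}$$

#### Step 3: Displacements add up

Write $d_j(x)=\gamma_jx-x$. Fix a large $R$ and a small $\eta>0$. Call $x$ *good* if $|d_j(y)-d_j(x)|\le\eta\,\varepsilon_j(x)$ for all $y$ in a subset of relative measure at least $1-\eta$ in the ball of radius $R\varepsilon_j(x)$ around $x$. By Claims 7.2 and 7.3, the measure of the set of good points tends to one.

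Fix $i\ge1$ and put $x'=\gamma_j^ix$. With probability tending to one, both $x$ and $x'$ are good and $\varepsilon_j(x')/\varepsilon_j(x)$ is close to $1$. By (7.2), we also have $|x'-x|\le R\varepsilon_j(x)/4$ outside a set whose measure is small when $R$ is large.

The two balls then overlap in a proportion that is bounded below in terms of $m$. For small $\eta$, some point $y$ satisfies both defining inequalities, and so $|d_j(x')-d_j(x)|\le3\eta\,\varepsilon_j(x)$. Hence $(d_j(\gamma_j^ix)-d_j(x))/\varepsilon_j(x)\to0$ in probability.

Summing over $0\le i<k$, we find that for every fixed $k$,
$$V_{j,\gamma_j^k}-k\,V_{j,\gamma_j}\to0\quad\text{in probability.}$$
Since $\gamma_j^k\in\Gamma_j$, this is incompatible with (7.2) and (7.3) once $k$ is large. Proposition 7.1 and Theorem 1.1 follow. ∎
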